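# Nagata's automorphism is wild over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Nagata's 1972 conjecture in every characteristic. It was known in characteristic $0$ (Shestakov–Umirbaev) and in characteristic at least $7$ (Kuroda, 2026). We also prove, over every field, that the three-dimensional tame group is an amalgam of three subgroups, and we determine the tame automorphisms that fix a variable.

## 1. Introduction

Let $k$ be a field of characteristic $p\ge0$, and let $R=k[x,y,z]$. An automorphism of $R$ is *tame* if it is a product of affine automorphisms and maps $(x+P(y,z),y,z)$. Otherwise it is *wild*. Nagata [N] conjectured that
$$\sigma=(x-2y\theta-z\theta^2,\ y+z\theta,\ z),\qquad \theta=xz+y^2,$$
is wild.

**Previous results.** Shestakov and Umirbaev [SU1, SU2] proved the conjecture for $p=0$. Their theory was reworked by Kuroda [K1, K2] and Lamy [L]. Recently Kuroda [K3] proved the conjecture for $p\ge7$, giving the first wild automorphisms in positive characteristic. This left $p=2,3,5$ open.

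**Theorem A.** *Nagata's automorphism is wild over every field.*

Fix positive real weights $\alpha_1,\alpha_2,\alpha_3$ for $x,y,z$, linearly independent over $\mathbb Q$. Write $\deg$ for the weighted degree and $|\alpha|$ for the sum of the weights. Theorem A follows from a general criterion.

**Theorem B.** *Let $(f_1,f_2,f_3)$ be tame, with degrees $d_1>d_2>d_3$ and $d_1+d_2+d_3>|\alpha|$. Suppose that no ratio $d_i/d_j$ equals $4/3$, or $s/2$ with $s\ge3$ odd. Then $d_2\in\mathbb Nd_3$, or $d_1$ is the degree of an element of $k[f_2,f_3]$.*

**Theorem C.** *An automorphism $(f,g,z)$ is tame if and only if it is a product of affine automorphisms fixing $z$ and maps $(x+P(y,z),y,z)$.*

Write $[f_1,\dots,f_r]$ for the linear span of $1,f_1,\dots,f_r$. The triangle complex $\mathcal C$ of [L, LP] has a triangle $[f_1]\subset[f_1,f_2]\subset[f_1,f_2,f_3]$ for each tame $(f_1,f_2,f_3)$.

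**Theorem D.** *The complex $\mathcal C$ is simply connected. Hence the tame group is the amalgamated product of the stabilisers of $[z]$, $[y,z]$ and $[x,y,z]$ along their pairwise intersections.*

All four theorems hold over every field, and are new for $p=2,3,5$. For $p=0$, Theorem C is due to [SU2], and Theorem D to Umirbaev, Wright and Lamy [U, W, L]. I know of no earlier proof of Theorem D in any positive characteristic. For $p=0$ and $p\ge7$, Kuroda's criterion also describes the reductions at the exceptional ratios, which Theorem B does not. The proofs below do not rely on any of these results.

**Method.** Our argument resembles the *transport of curvature* of Lamy and Przytycki [LP]. Disc diagrams in $\mathcal C$ can have vertices of positive curvature. Lamy and Przytycki draw arrows that carry the excess to neighbouring vertices, check locally that it is absorbed, and conclude by a global count.

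We study the degree function on the same complex. Our defects are peaks whose descending edges cannot be joined at a lower level. We do not try to exclude them. We show that each surplus descending direction leads to a local minimum of a special shape, and we join the two by an arrow. Each local minimum carries at most one arrow. A count, which takes the place of Gauss–Bonnet, then shows that only the identity is left unmatched.

The algebraic input is a characteristic-free Shestakov–Umirbaev inequality, proved with the Cartier operator. Virtual degrees, resonance, minimal lines and the squares of §5 are taken from [L]. The use of degrees of differential forms goes back to [SU1, K1].

## 2. Degree inequalities

The degrees of nonzero polynomials form a discrete subset of $\mathbb R_{\ge0}$, and $\deg0=-\infty$. Polynomials of equal degree have proportional leading terms. We freely multiply all degrees by a positive constant.

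The degree of a differential form is defined by giving $dx,dy,dz$ the weights of $x,y,z$. Thus
$$\deg f\omega=\deg f+\deg\omega,\qquad \deg(\omega\wedge\omega')\le\deg\omega+\deg\omega',\qquad \deg df\le\deg f.$$
Nonzero $1$-, $2$- and $3$-forms have positive degree.

If $k[f,g,h]=R$, we call $[f]$ a *point*, $[f,g]$ a *line*, and $[f,g,h]$ a *vertex*. For a line $L=[f,g]$, put
$$N(L)=\deg(df\wedge dg)>\min_i\alpha_i .$$
Letter subscripts such as $P_f$ denote partial derivatives. Let $\partial=\partial/\partial h$ in the coordinates $(f,g,h)$. Since $df\wedge dg\wedge dQ=\partial Q\cdot df\wedge dg\wedge dh$, we have
$$\deg\partial Q<\deg Q+N(L)\qquad(0\ne Q\in R).\tag{D}$$

**Proposition 2.1.** *Let $L=[f,g]$ be a line. For $P\in k[f,g]$, write $P(f+T,g)=\sum_jP^{[j]}T^j$. Then*
$$\deg P^{[j]}\le\deg P+j\kappa,\qquad\text{where }\kappa=\deg g-N(L).$$

*Proof.* Put $N=N(L)$. The identity $dP\wedge dg=P_f\,df\wedge dg$ gives the case $j=1$. If $p=0$, iterate it.

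Let $p>0$. We may assume that $k$ is perfect. By Cartier's theorem [Ka, Theorem 7.2], there is an additive bijection from $\Omega^2_R$ to the closed $2$-forms modulo exact ones, given by
$$u\,dv\wedge dw\longmapsto u^pv^{p-1}w^{p-1}dv\wedge dw\qquad(u,v,w\in R).$$
It multiplies multidegrees in $x,y,z$ by $p$. So its inverse $C$ satisfies $\deg C(\omega)\le(\deg\omega)/p$ for every closed $2$-form $\omega$.

For a power $q$ of $p$, each $Q\in k[f,g]$ has a unique expansion $Q=\sum_{0\le i,j<q}Q_{ij}^qf^ig^j$ with $Q_{ij}\in k[f,g]$. Put $\tau_q(Q)=Q_{q-1,q-1}$. For $0\le i,j<p$, the form $f^ig^j\,df\wedge dg$ is exact unless $i=j=p-1$. Hence $C(Q\,df\wedge dg)=\tau_p(Q)\,df\wedge dg$. Since $\tau_q$ is an iterate of $\tau_p$, we get
$$q\deg\tau_q(Q)\le\deg Q-(q-1)N.$$
For $S\in k[f,g]$, expanding modulo $T^q$ gives
$$S^{[q-1]}=\sum_{j<q}\tau_q(g^{q-1-j}S)^q\,g^j.$$
Therefore $\deg S^{[q-1]}\le\deg S+(q-1)\kappa$. Writing $T^r=((f+T)-f)^r$, we have
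$$S^{[q-1-r]}=\sum_i\binom ri(-f)^{r-i}(f^iS)^{[q-1]}\qquad(0\le r<q).$$
It follows that
$$\deg S^{[q-1-r]}\le\deg S+r\deg f+(q-1)\kappa.\tag{1}$$

Let $P\neq0$, and let $j$ be the largest index at which $\deg P^{[j]}-j\kappa$ is maximal. If $j=0$ we are done. Otherwise write $q-1=tj+r$ with $0\le r<j$. By the choice of $j$, the polynomial $(P^t)^{[tj]}$ has degree exactly $t\deg P^{[j]}$. Apply (1) to $S=P^t$, divide by $t$, and let $q\to\infty$. This gives $\deg P^{[j]}-j\kappa\le\deg P$, as required. ∎

Kuroda [K3] obtains a related bound, with a correction term involving the $p$-adic valuation of $j!$. The passage from such a bound to Corollary 2.2 follows [K3, §2].

Write a line as $L=[f,g]$ with $\deg f>\deg g$. It is *resonant* if $\deg f\in\mathbb N\deg g$. The *virtual degree* $\operatorname{vdeg}P$ of $P\in k[L]$ is the largest degree of a monomial $f^ig^j$ occurring in $P$. It does not depend on the choice of $f,g$. The terms of that degree make up the *top form* of $P$. Call $P$ *exotic* if $\deg P<\operatorname{vdeg}P$.

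If $P$ is exotic, its top form vanishes at the leading terms $(\bar f,\bar g)$. Then $(\deg f,\deg g)=(m\delta,n\delta)$ with coprime $m>n\ge1$, and the top form is
$$(X^n-\lambda Y^m)^rH(X,Y),\qquad r\ge1,\quad \bar f^n=\lambda\bar g^m,\quad H(\bar f,\bar g)\ne0.$$
Call $P$ *basic* if $r=1$ and $H$ is constant. Call it *double* if $r=2$ and $H$ is constant.

**Corollary 2.2.** *An exotic $P$ satisfies*
$$\deg P\ge r\big((mn-m-n)\delta+N(L)\big)+\operatorname{vdeg}H.$$
*In particular, if $L$ is not resonant, then*
$$\deg P\ge(n-1)\deg f-\deg g+N(L).\tag{E}$$

*Proof.* Suppose $n\ne0$ in $k$. Then $\bar f$ is a root of multiplicity exactly $r$ of the top form at $Y=\bar g$. So $\deg P^{[r]}=\operatorname{vdeg}P-r\deg f$, and Proposition 2.1 gives
$$\deg P\ge\operatorname{vdeg}P-r(\deg f+\deg g-N(L)).$$
If $n=0$ in $k$, then $m\ne0$ in $k$, and we get the same inequality by exchanging $f$ and $g$. Finally, $\operatorname{vdeg}P=rmn\delta+\operatorname{vdeg}H$. ∎

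## 3. Cusp lines

Let $L=[a,b]$ be a line of degrees $(s,2)$, with $s\ge3$ odd. Elements of $k[b]+k[b]a$ are not exotic, and their degrees include every integer $\ge s-1$. A *key polynomial* of $L$ is a basic element of least degree. We write it as
$$\varphi=a^2+\beta a+\gamma,\qquad\beta,\gamma\in k[b],\quad\deg\beta\le s-1,\quad\deg\gamma=2s.$$
By (E), $\deg\varphi\ge s-2+N(L)$. By minimality, $\deg\varphi\notin\mathbb Z$.

**Lemma 3.1.** *Let $s=3$ and let $P$ be double. Then $\deg P>\deg\varphi+1$. If $\deg P<2\deg\varphi$, then $\deg\varphi\ge3/2$.*

*Proof.* Since $\deg\varphi>1$, we may assume $\deg P<2\deg\varphi$. Up to a scalar, $P=\varphi^2+A\varphi+B$ with $A,B\in k[b]+k[b]a$. As $\deg\varphi\notin\mathbb Z$, the leading term of $A\varphi$ cannot cancel that of either other summand. Hence $2\deg\varphi=\deg B>\deg A\varphi$. So $\deg B$ is an odd integer $\ge3$, and $\deg A<\deg\varphi<6$.

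If $p\ne2$, then $P_a=2\varphi\varphi_a+A\varphi_a+A_a\varphi+B_a$ has degree $\deg\varphi+3$. From $dP\wedge db=P_a\,da\wedge db$ we get $\deg P+2>\deg\varphi+3$.

If $p=2$, put $J(Q)=Q_a\varphi_b+Q_b\varphi_a$. Here $\deg\varphi_b=4$ and $\deg\varphi_a\le2$. Thus $\deg J(B)=\deg B+1$ and $\deg J(A)\le\deg A+1$. From
$$dP\wedge d\varphi=(J(B)+\varphi J(A))\,da\wedge db$$
we get $\deg P+\deg\varphi>2\deg\varphi+1$. ∎

A *cusp line* is a nonresonant line $[a,b]$, with $\deg a>\deg b$, such that $k[a,b]$ has an exotic element of degree $<\deg a$. By (E), $(n-2)m<n$, so $n=2$. We therefore rescale its degrees to $(s,2)$.

**Lemma 3.2.** *Let $L=[a,b]$ be a cusp line of degrees $(s,2)$.*

1. *An exotic $P$ of degree $<s$ either lies in $k^*\varphi+k[b]$, or is double with $s=3$. In both cases $s-2+N(L)\le\deg\varphi\le\deg P$. In particular $N(L)<2$.*
2. *If $p\ne2$, then $\deg\varphi_a=s$. If $p=2$, then $\varphi_a=\beta$ has degree $s-1$, and $\deg da=\deg db+s-1$.*
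3. *Let $s=3$. If $p\ne2$, replace $a$ by $a+\beta/2$, so that $\beta=0$. Then*
$$(\deg\varphi_a,\deg\varphi_b)=\begin{cases}(3,4)&p\ne2,3,\\(2,4)&p=2,\\(3,2)&p=3.\end{cases}$$
*If $p=3$, then also $\deg db>1$.*

*Proof.* (1) By Corollary 2.2, $P$ is basic, or $s=3$ and $P$ is double. In the second case apply Lemma 3.1. In the first, some $P-\lambda\varphi$ has virtual degree $<2s$, so it is not exotic. Its degree is $<s$, so it lies in $k[b]$.

(2) The case $p\ne2$ is clear. Let $p=2$. Then $\deg\varphi_b=2s-2>s$, whereas $d\varphi=\beta\,da+\varphi_b\,db$ has degree $<s$. Hence
$$\deg\beta+\deg da=2s-2+\deg db.$$
Since $\deg da\le s$ and $\deg db>0$, we get $\deg\beta>s-2$. So $\deg\beta=s-1$.

(3) Only $p=3$ needs an argument. Here $\varphi_b\in[b]$. Cancellation in $d\varphi$ gives $3+\deg da=\deg\varphi_b+\deg db$. Hence $\deg\varphi_b=2$ and $\deg db=1+\deg da$. ∎

We always use the normalisation in (3) when $s=3$.

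**Lemma 3.3.** *Suppose that $[a,b]$ and $[a+c,b]$ are cusp lines of degrees $(s,2)$, and that $e=\deg c\in(1,s)\setminus\mathbb Z$. Then*
$$p=2,\qquad e=s-\tfrac12,\qquad\deg db\le\tfrac12,\qquad\deg dc>s-1.$$

*Proof.* Let $\varphi'=(a+c)^2+\beta'(a+c)+\gamma'$ be a key polynomial of the second line. The difference
$$\varphi'-\varphi=c(2a+\beta'+c)+B,\qquad B=(\beta'-\beta)a+\gamma'-\gamma,$$
has degree $<s$. The first summand has degree $e+s$ if $p\ne2$, and $e+\max(e,s-1)$ if $p=2$. This exceeds $s$, so it equals the integer $\deg B$. Hence $p=2$, $e=s-\frac12$ and $\deg B=2s-1$.

It follows that $\deg(\beta'-\beta)=s-1$ and $\deg(\gamma'-\gamma)\le2s-2$. Therefore
$$d(\varphi'-\varphi)=\beta'\,dc+(\beta'-\beta)\,da+G\,db,\qquad\deg G\le2s-3.$$
The middle term has degree $2s-2+\deg db$, and only the first term can cancel it. So $\deg dc=s-1+\deg db$. Now use $\deg dc\le e$. ∎

## 4. Arrows, and the proofs of the theorems

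### The graph

Let $\Gamma$ be the graph of vertices $[f_1,f_2,f_3]$ with $(f_1,f_2,f_3)$ tame. Two distinct vertices are adjacent if they contain a common line. This graph is connected.

A subgraph is *pinned* if all its vertices contain a common point. Attach a disc to every pinned closed path, and let $X$ be the $1$-skeleton of the universal cover of the resulting complex. Every connected pinned subgraph of $\Gamma$ lifts isomorphically to $X$, through any lift of one of its vertices.

We work in $X$ and name vertices by their images in $\Gamma$. Each local configuration below is connected and pinned, and is lifted through the vertex under discussion. For Theorems A, B and C one may simply read $X=\Gamma$.

The nonconstant elements of a vertex $v$ have exactly three degrees $d_1>d_2>d_3$. Choose $f_i\in v$ of degree $d_i$, and put $\deg v=d_1+d_2+d_3$. This is the minimum of $\deg f+\deg g+\deg h$ over all presentations $v=[f,g,h]$. It is at least $\deg(df_1\wedge df_2\wedge df_3)=|\alpha|$.

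A line $L\subset v$ misses exactly one degree $d_i$. We say that $L$ has *kind* $i$, and call $d_i$ its *third degree* in $v$.

- The only line of kind 1 is the *minimal line* $[f_2,f_3]$.
- The lines of kind 2 are $[f_1+\mu f_2,f_3]$ with $\mu\in k$.
- The lines of kind 3 are those not containing $f_3$.

A *move* from $v$ is an edge to a vertex of degree $\le\deg v$. If $h\in v$ has the third degree of $L$, the moves along $L$ replace $h$ by $h+P$, where $P\in k[L]\setminus L$ and $\deg P\le\deg h$.

Call $L$ *active* at $v$ if it is nonresonant, has kind 2 or 3, and $k[L]$ has an exotic element of degree at most its third degree $e$. An active line is a cusp line. Scaling its degrees to $(s,2)$, we have
$$s-2+N(L)\le\deg\varphi\le e<s.\tag{2}$$
In particular $N(L)<\min(e,2)=d_3$. The definitions also give:

**(M)** *Let $[f,g]$, with $\deg f>\deg g$, be a nonresonant, inactive line of kind 2 or 3. Every move along it has $P\in k[g]$. There are no such moves if its third degree is $<2\deg g$, and in particular none if it has kind 3.*

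### The local statement

A *plateau* is a connected component of the subgraph spanned by the vertices of some fixed degree $D$. All its vertices have the same triple $(d_1,d_2,d_3)$. An *exit* of the plateau is an adjacent vertex of smaller degree. Two exits are *equivalent* if they lie in the same component of $X_{<D}$, the subgraph spanned by the vertices of degree $<D$. A *sink* is a plateau with no exit.

A plateau is *regular* if $d_2\in\mathbb Nd_3$ or if none of its vertices has an active line. Otherwise it is *singular*.

**Proposition 4.1.** *All exits of a regular plateau are equivalent. If there is an exit, then every vertex of the plateau has one along a line containing $f_3$. If moreover $d_2\notin\mathbb Nd_3$, this line can be taken to be the minimal line.*

**Proposition 4.2.** *One can draw arrows, each from a sink to a singular plateau having an exit in that sink, with the following properties.*

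1. *At most one arrow starts at each sink.*
2. *For each plateau $\Pi$, every class of exits, with at most one exception, meets a sink that has an arrow to $\Pi$.*
3. *A sink with an arrow has two degrees in ratio $4/3$ or $s/2$, with $s\ge3$ odd. It also satisfies $d_3>\min_i\alpha_i$.*

These are proved in §§5–6. We first deduce the theorems.

### The count

**Proposition 4.3.** *At most one sink of $X$ has no arrow.*

*Proof.* We show by induction on $D$ that each component of $X_{\le D}$ contains at most one sink with no arrow to a plateau of degree $\le D$. This suffices, since $X$ is connected.

Fix such a component. We may assume that it is not itself a sink. Form a connected graph whose nodes are the plateaus $\Pi$ of degree $D$ and the components $K$ of $X_{<D}$ contained in it. Join $\Pi$ to $K$ if $\Pi$ has an exit in $K$. Orient this edge towards $\Pi$ if $K$ contains a sink with an arrow to $\Pi$, and towards $K$ otherwise.

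By Proposition 4.2(2), each $\Pi$ has at most one outgoing edge. By induction and Proposition 4.2(1), so does each $K$. For the same reason, if $K$ contains a sink with no arrow to a plateau of degree $\le D$, then it contains only one, and $K$ has no outgoing edge.

Finally, at most one node has no outgoing edge. Indeed, a shortest path between two such nodes would contain a node with two outgoing edges. ∎

The plateau of any lift of $[x,y,z]$ is a sink. Its degrees are independent over $\mathbb Q$, so it has no arrow. Hence **every other sink has an arrow**.

*Proof of Theorem B.* By the assumption on ratios, the plateau of $[f_1,f_2,f_3]$ is regular and is not a sink with an arrow. Its degree exceeds $|\alpha|$, so it is not a sink at all. Apply Proposition 4.1. ∎

*Proof of Theorem A.* Put $t=\deg\theta=\max(\alpha_1+\alpha_3,2\alpha_2)$. In every characteristic, the components of $\sigma$ have degrees
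$$d_1=2t+\alpha_3,\qquad d_2=t+\alpha_3,\qquad d_3=\alpha_3.$$
These are pairwise independent over $\mathbb Q$, and their sum exceeds $|\alpha|$. In particular $k[f_2,f_3]$ has no exotic elements. If $\sigma$ were tame, Theorem B would give $d_1=id_2+jd_3$ with $i,j\in\mathbb N$. But this equation forces $i=2$ and $j=-1$. ∎

For the last two proofs, choose $\alpha_3<\alpha_2<\alpha_1<2\alpha_3$. Polynomials of degree $\le\alpha_1$ are then affine, so each lift of $[x,y,z]$ is a plateau by itself. By Proposition 4.3 there is only one lift. Thus $X=\Gamma$.

*Proof of Theorem C.* Let $v\ne[x,y,z]$ be a tame vertex containing $z$. Then $d_3=\alpha_3$. An active line would give $d_3>N(L)>\alpha_3$, so the plateau of $v$ is regular. By Proposition 4.2(3), it is not a sink. By Proposition 4.1, $v$ has a lower neighbour containing $z$.

By induction, $v$ is joined to $[x,y,z]$ through vertices containing $z$. Up to affine changes fixing $z$, each edge of this path replaces $(f,g,z)$ by $(f+P(g,z),g,z)$. The converse is clear. ∎

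*Proof of Theorem D.* The preceding proof shows that the link of $[z]$ in $\mathcal C$ is connected. By transitivity, so is the link of every point. Hence every loop in $\mathcal C$ is homotopic to one coming from $\Gamma$. Since $X=\Gamma$, that loop is a product of conjugates of pinned loops. A pinned loop lies in the star of a point, so it is contractible in $\mathcal C$.

The tame group acts on $\mathcal C$ with a triangle as strict fundamental domain. A group acting in this way on a simply connected complex is the direct limit of the stabilisers of the faces of that triangle [BH, II.12.21]. ∎

## 5. Regular plateaus

We prove Proposition 4.1. Let $\Pi$ be a regular plateau of degree $D$. We compare the exits at a single vertex, and then the exits at the two ends of an edge of $\Pi$.

**Resonant lines.** Let $L=[f,g]$ be a resonant line of kind 2 or 3 in $v\in\Pi$. Choose $f^-=f-\lambda g^m$ with $\deg f^-<\deg f=d_1$. For a vertex $w=[f,g,h]$ of degree $\le D$, where $h$ has the third degree, put $w^-=[f^-,g,h]$.

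Then $w^-$ is a lower neighbour of $w$ along its minimal line. All the $w^-$ contain the line $[f^-,g]$, and the configuration is pinned at $[g]$. Thus an exit along $L$ is equivalent to an exit along the minimal line of $v$. Also, the ends of an edge of $\Pi$ along $L$ have equivalent exits along their minimal lines.

**The case $d_2\in\mathbb Nd_3$.** No line of kind 3 is active, because (2) would give $d_3>d_2/2$. Choose $f_2^-=f_2-\lambda f_3^m$ of degree $<d_2$. Consider the vertices $[f,f_2^-,f_3]$, where $k[f,f_2,f_3]=R$ and $\deg f\le d_1$. They have degree $<D$ and contain a common line.

Every line of kind 2 in $v$ lies in one of them. Every vertex of degree $\le D$ on the minimal line of $v$ is adjacent to one of them. All of this is pinned at $[f_3]$. Together with (M) and the resonant case, it shows that all exits at $v$ are equivalent, and that adjacent vertices of $\Pi$ have equivalent exits.

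**The case $d_2\notin\mathbb Nd_3$.** There are no active lines. By (M) and the resonant case, every exit at $v$ is equivalent to one along its minimal line. Exits along that line are mutually adjacent.

It remains to compare the ends of an edge of $\Pi$ along a line that is neither minimal nor resonant. By (M), they have the form $[f_1,f_2,f_3]$ and $[f_1,f_2+P(f_3),f_3]$. An exit $[f,f_2,f_3]$ of the first gives an adjacent exit $[f,f_2+P(f_3),f_3]$ of the second. This square is pinned at $[f_3]$. ∎

## 6. Singular plateaus

We now prove Proposition 4.2. Throughout, $L=[a,b]$ is active at $v=[a,b,c]$, the element $c$ has the third degree $e$, and $\varphi$ is a key polynomial of $L$. The minimal line of $v$ is $M=[b,c]$. Unless stated otherwise, $L$ has degrees $(s,2)$.

If $L$ has kind 3, then (2) gives
$$s=3,\qquad1<e<2,\qquad\deg\varphi\le e,\qquad N(L)\le e-1.\tag{3}$$

**Lemma 6.1.** *Suppose $L$ has kind 3. Then no line of kind 2 is active at $v$. Moreover, $k[M]$ has no exotic element of degree $\le3$, unless $e=4/3$.*

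*Proof.* Let $L'\ne L$ be a line of $v$, and let $\partial$ be the derivation in (D) that kills $L'$. Then $\partial\varphi$ is a nontrivial linear combination of $\varphi_a$ and $\varphi_b$. By Lemma 3.2(3) it has degree $\ge2$. Hence $N(L')>2-e$.

An active line $L'$ of kind 2 has degrees $(3,e)$ in ratio $s'/2$ with $s'$ odd. So $s'=5$ and $e=6/5$. Then (E) gives $N(L')\le1/5<2-e$, a contradiction.

Suppose $k[M]$ has an exotic element of degree $\le3$, and write $2/e=m/n$ in lowest terms. By (E), $2n-2e<3$, so $n\le3$. If $n=3$, this gives $e>3/2$, whereas $e=6/m\le3/2$. So $n=2$ and $e=4/3$. ∎

### 6.1. Plateaus with an active line of kind 2

Let $\Pi$ be singular, and let $L$ have kind 2 at $v\in\Pi$. Then $\max(2,s-2)<e<s$. Also $e\notin\mathbb Z$, since $e=s-1$ would make $\Pi$ regular.

**The moves from $v$.** Lines of kind 3 are nonresonant, as $s<2e$. They are inactive by Lemma 6.1, so they carry no moves.

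Next, $k[M]$ has no exotic element of degree $\le s$. If there were one, we could write $e/2=m/n$ in lowest terms, with $n\ge3$. There are two cases.

- If $s\ge5$, then (D) gives $N(M)>\deg\varphi_a-e\ge s-1-e$. The bound (E) then exceeds $e+s-3>s$.
- If $s=3$, then either $n\ge4$, or $n=3$ and $e=8/3$. In both cases $(n-1)e-2>3$.

Since $e+2>s$, all elements of $k[M]$ of degree $\le s$ therefore lie in $kc+k[b]$. By (M), every move from $v$ is either along an active line of kind 2, or is a *trivial move* to
$$[a+P,\ b,\ c+Q],\qquad P,Q\in k[b],\quad\deg P<s,\quad\deg Q<e.$$
A trivial move preserves the degree. It takes an active line $[a+\mu c,b]$ to the active line $[a+\mu c+P+\mu Q,b]$, which generates the same algebra with the same virtual degrees.

Thus every vertex of $\Pi$ has an active line of kind 2. The plateau and its exits are pinned at $[b]$, as are all the paths used in this subsection.

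**The exits.** Call the algebras generated by these active lines the *algebras of $\Pi$*. Let $A=k[a,b]$ be one of them, and let $g$ have least degree in $c+A$. Every exit along an active line generating $A$ has the form $[a+P(b),b,g']$, with $\deg P<s$, $g'\in g+A$ and $\deg g'<e$. It is equivalent to
$$u=[a,b,g]$$
via $[a+P(b),b,g]$. So each algebra accounts for at most one class of exits. If $\Pi$ has only one algebra, we draw no arrow.

Suppose that $\Pi$ has several algebras, and that $A$ gives an exit. Some vertex of $\Pi$ has two active lines, one of which generates $A$. Otherwise $A$ would propagate along every edge of $\Pi$ and be its only algebra. We take this vertex as $v$, with active lines $L=[a,b]$ and $[a+c,b]$. By Lemma 3.3,
$$p=2,\qquad e=s-\tfrac12,\qquad\deg db\le\tfrac12,\qquad\deg dc>s-1.$$

**Lemma 6.2.** *The degree $e'=\deg g$ satisfies $s-\frac32<e'<s-\frac12$ and $e'\notin\mathbb Z$. The plateau $\Sigma$ of $u$ is a sink, and it arises in this way from only one plateau $\Pi$.*

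*Proof.* The element $P=c-g\in A$ has degree $e\notin\mathbb Z$, so it is exotic. We use Lemma 3.2(1).

If $P\in k^*\varphi+k[b]$, then $\deg(dP\wedge db)=s-1+N(L)>2$. Both active lines have $N<2$, so $\deg(dc\wedge db)<2$. Hence $\deg(dg\wedge db)>s-1$, and $e'>s-\frac32$.

If $P$ is double, then $s=3$ and $\deg P=5/2$. Lemma 3.1 gives $\deg\varphi<3/2$, and then $2\deg\varphi\le5/2$. Subtract a multiple of $\varphi^2$ and apply Lemma 3.2(1) again, to get $P\in k\varphi^2+k\varphi+[b]$. Thus $\deg dP<2<\deg dc$, and $e'\ge\deg dg>2$.

This proves the bounds on $e'$. The only integer between them is $s-1$. It is the degree of a power of $b$, so it is excluded by the choice of $g$.

We now claim:

(†) No line of $u$ is resonant. The algebra $k[b,g]$ has no exotic element of degree $\le s$. The line $L$ is the only nonminimal line of $u$ whose algebra has an exotic element of degree $\le s-\frac12$.

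The first statement is clear from the degrees. For the other two, there are two cases.

*Suppose $e'>2$.* Lines of kind 3 have ratio $s/e'<3/2$, so they are not cusp lines. By Lemma 3.3, $L$ is the only cusp line of kind 2. For the minimal line, (E) exceeds $2e'-2>s$ when $s\ge5$. When $s=3$, the computation made above for $M$ applies.

*Suppose $e'<2$.* Then $s=3$ and $e'>3/2$. The minimal line has ratio $<4/3$, so $n\ge4$ and (E) exceeds $3$. Lines of kind 2 have ratio in $(3/2,2)$, so they are not cusp lines. Let $L'=[a+\mu g,b+\nu g]\ne L$ have kind 3. If $\nu=0$, it is not a cusp line, by Lemma 3.3. If $\nu\ne0$, then (D) gives
$$4=\deg(\mu\varphi_a+\nu\varphi_b)<\tfrac52+N(L').$$
So the bound (E) for $L'$ exceeds $5/2$. This proves (†).

Consider the connected set of vertices $[a+P(b),b,g']$ with $\deg P<s$, $g'\in g+A$ and $\deg g'=e'$. Statement (†) holds for each of them, with $[a+P(b),b]$ in place of $L$. By (†), (M), the inequality $\min(e'+2,2e')>s$ and the choice of $g$, no move leaves this set. So it equals $\Sigma$, and it is a sink.

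The ratio $d_1/d_3$ of $\Sigma$ is $s/2$ if $e'>2$, and lies in $(3/2,2)$ if $e'<2$. Hence $\Sigma$ determines $s$ and the scale. At any vertex of $\Sigma$, (†) then singles out a line, and $\Pi$ is the plateau containing the vertices of third degree $s-\frac12$ on that line. ∎

We draw an arrow from each such $\Sigma$ to $\Pi$, and call it an *arrow of the first family*. Then Proposition 4.2(2) holds for $\Pi$.

### 6.2. The degrees $(9,6,4)$

Let $L$ have kind 3, with $e=4/3$. Multiply all degrees by $3$. Then $v$ has degrees $(9,6,4)$, with $\deg\varphi\le4$ and $N(L)\le1$. The pair $(\deg\varphi_a,\deg\varphi_b)$ is $(6,12)$ if $p=2$, is $(9,6)$ if $p=3$, and is $(9,12)$ otherwise.

**Lemma 6.3.**

1. *Every exotic $Q\in k[b,c]$ of degree $\le9$ is basic. It has $\deg Q_c=8$ if $p\ne3$, and $\deg Q_c=6$ if $p=3$.*
2. *If $v$ has a lower neighbour along $M$, then the vertices of least degree on $M$ form a sink, of degrees $(\eta,6,4)$ with $7<\eta<9$.*

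*Proof.* (1) By (D), $N(M)>\deg\varphi_a-4$. Corollary 2.2 gives
$$9\ge r(2+N(M))+\operatorname{vdeg}H.$$
If $p\ne2$, then $N(M)>5$, so $Q$ is basic.

If $p=2$, then $N(M)>2$, so $r=1$ or $Q$ is double. Any exotic $S\in k[b,c]$ with $r=1$ has $\deg S_c=\operatorname{vdeg}S-4$. By (D) for the line $L$, it satisfies $\deg S>7+\operatorname{vdeg}H$. So if $r=1$, then $Q$ is basic. Also, a key polynomial of $M$ has degree $>7$. By Lemma 3.1, rescaled, double elements have degree $>9$.

For $p\ne3$, a basic $Q$ clearly has $\deg Q_c=8$. Let $p=3$. Then $Q_c\in M$ and $\deg Q_b=6$. By Lemma 3.2(3), $\deg db>3$. Cancellation in $dQ$ gives
$$\deg Q_c+\deg dc=6+\deg db>9.$$
Hence $\deg Q_c=6$, and $\deg db=\deg dc\le4$.

(2) Let $h=a-Q$ have least degree $\eta$ in $a+k[M]$. Then $\eta<9$, and $Q$ is exotic of degree $9$. If $p\ne3$, then (D) gives $8=\deg Q_c<\eta+1$. If $p=3$, the form
$$dh\wedge db=da\wedge db-Q_c\,dc\wedge db$$
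has degree $6+N(M)>11$, while $\deg db\le4$. In both cases $\eta>7$. By minimality, $\eta\ne8$.

Neither $\eta/4$ nor $\eta/6$ lies in $\frac12\mathbb Z$. So in a vertex of degrees $(\eta,6,4)$, the nonminimal lines are nonresonant and inactive. By (M) they carry no moves. ∎

### 6.3. The degrees $(6,4,3)$

Let $L$ have kind 3, with $e=3/2$. Multiply all degrees by $2$. Then $v$ has degrees $(6,4,3)$, with $\deg\varphi\le3$ and $N(L)\le1$. The pair $(\deg\varphi_a,\deg\varphi_b)$ is $(4,8)$ if $p=2$, is $(6,4)$ if $p=3$, and is $(6,8)$ otherwise.

Write $a=\lambda c^2+\ell$ with $\deg\ell<6$, and put $u=[\ell,b,c]$. Choose $h\in\ell+M$ whose degree $\eta$ is the third degree of $M$ in $u$. Thus $\eta<6$ and $\eta\ne3,4$.

**Lemma 6.4.**

1. *We have $\eta>2$. If $p=2$, then $\eta>4$.*
2. *Every line $L'$ of $u$ containing $c$ has $N(L')>1$.*
3. *There are no moves from $u$.*
4. *The vertex $u$ determines the point $[c]$.*

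*Proof.* Let $\partial_c=\partial/\partial c$ in the coordinates $(a,b,c)$.

(1) If $p\ne2$, then (D) gives $3=\deg\partial_ch<\eta+1$. If $p=2$, then $dh\in da+k\,db+k\,dc$. Since $\deg da=\deg db+4$, we get $\eta\ge\deg dh>4$.

(2) Each line $L'$ of $u$ is killed by a nonzero derivation $\partial$ with $\partial u\subset k$. We have
$$\partial\varphi=\varphi_a\,(2\lambda c\,\partial c+\partial\ell)+\varphi_b\,\partial b.$$
With (D), this gives the following.

- If $\partial c=0$, then $4\le\deg\partial\varphi\le8$, and $N(L')>1$.
- If $p\ne2$ and $\partial c\ne0$, then $\deg\partial\varphi=9$, and $N(L')>6$.
- If $p=2$ and $\partial b\ne0$, then $\deg\partial\varphi=8$, and $N(L')>5$.

(3) The largest degree of $u$ is less than twice the smallest. So no line is resonant, and a move along $L'$ requires an exotic element of degree at most the third degree of $L'$. We apply (E).

*The line $L'$ has degrees $\{4,3\}$.* We need $\eta\ge5+N(L')$. Then $L'=M$, and (2) gives $\eta>6$, which is false.

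*The line $L'$ has degrees $\{\eta,4\}$.* We need $(n-1)\max(\eta,4)-\min(\eta,4)<3$. The only solution is $\eta=8/3$. Then $p\ne2$ and $c\notin L'$, so $N(L')>6$, contradicting (E).

*The line $L'$ has degrees $\{\eta,3\}$.* We need $(n-1)\max(\eta,3)-\min(\eta,3)<4$. The only solutions are $\eta=9/4$ and $\eta=9/2$.

If $\eta=9/4$, then $p\ne2$ and $N(L')>1$. The bound (E) is $15/4+N(L')>4$, a contradiction.

If $\eta=9/2$, then $L'=[h',c]$ with $h'\in h+kb$. For $p=2$ we have $N(L')>5$, contradicting (E). For $p\ne2$, the cusp line $L'$ has a key polynomial $\chi$ of degree $\le4$. But
$$\partial_c\chi=\chi_c+\chi_{h'}\,\partial_ch'$$
has degree $9/2+3$, since $\deg\chi_c\le6$. This contradicts (D) for $L$.

(4) If $p=2$, then $[c]$ is the point of least degree in $u$. Let $p\ne2$, and suppose that $u$ also arises from data $\tilde L=[\tilde a,\tilde b]$ and $\tilde a=\tilde\lambda\tilde c^2+\tilde\ell$. By symmetry, assume $\deg\tilde c=3t$ with $t\ge1$. Then $N(\tilde L)\le t$.

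Let $\partial_0$ and $\partial_1$ be the partial derivatives with respect to $\tilde c$ and $\tilde\ell$ in the coordinates $(\tilde\ell,\tilde b,\tilde c)$. The derivation in (D) that kills $\tilde L$ is $\partial_0-2\tilde\lambda\tilde c\,\partial_1$. If $\partial_1c\ne0$, then by the list in (2) it sends $\varphi$ to an element of degree $9+3t$. This contradicts the bound $3+t$ from (D).

So $c\in[\tilde b,\tilde c]$. Since $\deg c\le\deg\tilde c$, we get $[c]=[\tilde c]$. ∎

### 6.4. The remaining plateaus

Let $\Pi$ be a singular plateau all of whose active lines have kind 3. We return to the scale (3). Fix an active line $L$, and let $\Lambda$ be the clique of vertices containing it. The line $L$ is active at every $v=[a,b,c]\in\Lambda\cap\Pi$.

For such a $v$, put $W=v+kc^2$ and define a pinned clique $F(v)$ as follows.

- If $e\ne3/2$, it consists of the vertices containing $M=[b,c]$.
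- If $e=3/2$, it consists of the vertices $v'$ with $c\in v'\subset W$. Any two of them share a line, because $\dim W=5$.

**Lemma 6.5.** *Let $v'\in F(v)\cap\Pi$. If $L'$ is active at $v'$, then $L'=L$ and $v'=v$.*

*Proof.* Write $L'=[a',b']$, so that $v'=[a',b',c]$. Let $\partial=\partial/\partial c$ in these coordinates. By (D) and (3),
$$\deg(\varphi_a\,\partial a+\varphi_b\,\partial b)<2e-1.\tag{4}$$

*Suppose $v'\not\subset W$.* Then $e\neq3/2$. Up to a scalar, $a'=a+Q$, where $Q\in k[M]$ has degree $\le3$ and is not in $M+kc^2$. So $Q$ is exotic, and $e=4/3$ by Lemma 6.1.

Use the scale of §6.2, and apply Lemma 6.3(1) to $(v',L')$. It shows that $\varphi_a\,\partial a=-\varphi_a\,\partial Q$ has degree at least $14$. On the other hand, $\partial b\in k$ and $\deg\varphi_b\le12$. This contradicts (4), whose right side is $5$ in that scale.

Thus $v'\subset W$. Then $W=v'+kc^2$, and so $\partial a,\partial b\in k+kc$.

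*Suppose $e\le3/2$.* The elements $\varphi_a,\varphi_b,c\varphi_a,c\varphi_b$ have distinct degrees, all at least $2$. By (4), $\partial a=\partial b=0$. If $p\ne2$, the kernel of $\partial$ on $W$ is $L'$, so $L'=L$.

If $p=2$, this kernel is $L'+kc^2$. We also have $b\in v'$. This is clear for $e<3/2$. For $e=3/2$, Lemma 6.4(1) shows that the elements of $W$ of degree $\le2$ form $M$, so $[b',c]=M$. We may therefore take $b'=b$ and $a'=a+\mu c^2$.

Let $\varphi'=a'^2+\beta'a'+\gamma'$ be a key polynomial of $L'$. Since $da'=da$,
$$\beta'\,d\varphi+\beta\,d\varphi'=(\beta'\varphi_b+\beta\varphi'_b)\,db.$$
The left side has degree at most $2+e<4$. Let $\beta_1,\beta_1'$ be the coefficients of $b$ in $\beta,\beta'$. They are nonzero by Lemma 3.2(2). Modulo $k[b]$ and terms of degree $\le3$, the coefficient of $db$ is $\beta_1\beta_1'\mu\,bc^2$. Since $\deg bc^2\in(4,5]$, this term cannot cancel. Hence $\mu=0$ and $L'=L$.

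*Suppose $e>3/2$.* Then $\deg c^2>3$, so $v'=v$ and $\partial a,\partial b\in k$. If $L'\ne L$, then (4) and Lemma 3.2(3) leave two possibilities. The first is $p=2$ and $L'=[a+\mu c,b]$ with $\mu\neq0$. This is excluded by Lemma 3.3.

The second is $p=3$ and $L'=[a,b']$, where $b'=b+\nu c$ and $\nu\ne0$. Write
$$\varphi=a^2+\gamma(b),\qquad\varphi'=a^2+\beta'(b')a+\gamma'(b').$$
By (D) for $L$, we have $\deg\varphi'_{b'}<2e-1<3$. So $\beta'$ is constant. The cubics $\gamma$ and $\gamma'$ have the same leading coefficient. Hence $\varphi'-\varphi$ is a nonzero multiple of $c^3$, plus terms of degree $\le4$. Its degree is $3e>4$, contradicting $\deg\varphi,\deg\varphi'\le e$. ∎

**Lemma 6.6.** *Every move from $v'\in F(v)\cap\Pi$ stays in $F(v)$, except for the moves from $v$ along $L$.*

*Proof.* Lemma 6.5 and (M) deal with the lines of kind 3.

If $e\ne3/2$, the lines of kind 2 are nonresonant and inactive. They carry no moves, by (M). Moves along $M$ stay in $F(v)$.

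Let $e=3/2$, and use the scale and the vertex $u$ of §6.3, so that $W=u+kc^2$. The minimal line $[b',c]$ of $v'$ lies in $u$. By Lemma 6.4(2) and (E), the exotic elements of $k[b',c]$ have degree $>6$. So its elements of degree $\le6$ lie in $W$.

A line of kind 2 has the form $[\lambda'c^2+\ell',c]$, where $[\ell',c]$ is a line of $u$. Its algebra is $k[\ell',c]$. The elements of this algebra of degree $\le4$ lie in $[\ell',c]\subset W$. This follows from (E) if $[\ell',c]$ has degrees $\{4,3\}$, and from Lemma 6.4(3) if it has degrees $\{\eta,3\}$.

So moves along lines of kinds 1 and 2 stay in $F(v)$. ∎

It follows that $\Pi$ lies in the union of the cliques $F(v)$, and that each exit lies in $\Lambda$ or in some $F(v)$. Exits in the same clique are equivalent.

If $e\ne3/2$, then $3\notin2\mathbb N+e\mathbb N$. So by Lemma 6.1, $F(v)$ can contain an exit only if $e=4/3$ or $e=3/2$. For every $F(v)$ containing an exit, we draw an arrow to $\Pi$:

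- if $e=4/3$, from the sink of Lemma 6.3(2) (*second family*);
- if $e=3/2$, from the sink $\{u\}$ of Lemma 6.4 (*third family*).

Only the class of exits in $\Lambda$ can be left without an arrow. So Proposition 4.2(2) holds for $\Pi$.

### 6.5. End of the proof of Proposition 4.2

Property (2) has been checked for singular plateaus. For regular plateaus it follows from Proposition 4.1.

For (1), we first check that a sink has at most one arrow within each family. For the first family this is Lemma 6.2. A sink of the second family determines its minimal line $M$. A sink $\{u\}$ of the third family determines $[c]$, by Lemma 6.4(4), and hence $W=u+kc^2$. In both cases the sink determines the clique $F(v)$ through it and the degree of $\Pi$. So it determines $\Pi$.

The families are told apart by the ratio $d_2/d_3$ of the sink.

| Family | Characteristic | $d_2/d_3$ |
|---|---|---|
| first | $p=2$ | less than $4/3$, or greater than $7/4$ |
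| second | any | $3/2$ |
| third | any | less than $3/2$, and equal to $4/3$ if $p=2$ |

This proves (1).

Finally, the sinks in the three families have two degrees in ratio $s/2$, $3/2$ and $4/3$ respectively. In the scales used above, they satisfy respectively
$$d_3>\tfrac32\ge N(L),\qquad d_3=4>N(L),\qquad d_3>2>N(L).$$
Since $N(L)>\min_i\alpha_i$, this proves (3). ∎
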